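# The loop O(n) model has its phase transition at Nienhuis' point for n close to one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nienhuis predicted that the loop $O(n)$ model on the hexagonal lattice has a single phase transition, at edge-weight $x_c(n)=(2+\sqrt{2-n})^{-1/2}$. We prove this for edge-weights $x\le1$ and all $n$ in an interval $[1,n_0]$ with $n_0>1$. Loop sizes decay exponentially below $x_c(n)$, and large loops appear from $x_c(n)$ on.

No monotonicity in $x$ is known. We replace it by an exact renormalisation, which removes the loop weights one scale at a time and compares the model to an Ising model at every scale. This shows that only one value of $x$ can be critical. The parafermionic observable identifies that value.

## 1 Introduction

The loop $O(n)$ model interpolates between the self-avoiding walk ($n=0$), the Ising model ($n=1$) and the level lines of integer-valued Lipschitz functions ($n=2$). Its phase diagram was predicted by Nienhuis [N]; see [PS] for a survey. For $n\le2$, loops should be small when $x<x_c(n)$ and macroscopic when $x\ge x_c(n)$, where
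$$x_c(n)=\frac1{\sqrt{2+\sqrt{2-n}}}.$$
Glazman and Manolescu [GM1] confirmed the prediction at $(n,x)=(2,1)$. They point to the lack of monotonicity as a main obstacle to understanding the rest of the diagram. To our knowledge, the literature locates the transition for no $n\in(1,2)$, and does not show that it is unique. We do both on an interval of values of $n$.

### 1.1 The loop O(n) model

A loop configuration $\omega$ is a subgraph of the hexagonal lattice $\mathbb H$ in which all degrees are even. In a finite domain it receives the weight $x^{|\omega|}n^{\ell(\omega)}$, where $|\omega|$ counts edges and $\ell(\omega)$ counts loops. For $n\ge1$ and $nx^2\le1$, the measures with empty boundary conditions have an infinite-volume limit $\mathbb P_{n,x}$ [DGPS]. Write $\Lambda_r$ for the set of faces within distance $r$ of the origin.

The model has *exponential decay* if, for some $c>0$, the $\mathbb P_{n,x}$-probability that a loop of diameter at least $r$ surrounds the origin is at most $e^{-cr}$. It has *macroscopic loops* if, for some $c>0$, all large $r$ and all boundary conditions, the annulus $\Lambda_{2r}\setminus\Lambda_r$ contains a loop surrounding the origin with probability at least $c$.

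**Theorem 1.1.** *There exists $n_0>1$ such that, for every $n\in[1,n_0]$:*

1. *for $0<x<x_c(n)$, the model has exponential decay;*
2. *for $x_c(n)\le x\le1/\sqrt n$, the model has macroscopic loops.*

For $n\in[1,2]$ and $x\in[1/\sqrt2,1]$, every translation-invariant Gibbs measure has infinitely many loops around each face [GHZ]. Hence, for $n\le n_0$, the point $x_c(n)$ is the only transition between small and large loops in $(0,1]$.

The proof also shows that large loops avoid each other at the critical point, as is expected of the dilute phase.

**Theorem 1.2.** *For $n\in[1,n_0]$ and $x=x_c(n)$, the probability that four strands of $\omega$ cross $\Lambda_R\setminus\Lambda_r$ is at most $C(r/R)^{11/5}$.*

The constant $n_0$ is not explicit, and the proof does not cover all of $(1,2)$.

### 1.2 Earlier work

The critical point is classical for $n=1$, and was found by Duminil-Copin and Smirnov for $n=0$ [DS]. Duminil-Copin, Glazman, Peled and Spinka [DGPS] proved a dichotomy for $n\ge1$ and $nx^2\le1$. They also showed that loops are macroscopic at $x_c(n)$ when $n\in[1,2]$. Their results say nothing about nearby values of $x$.

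Exponential decay is known for $n>1$ and $x<1/\sqrt3+\epsilon(n)$ [GM2], after earlier work of Taggi [T]. Large loops are known near $(1,1)$ [CGHP], for $n=2$ and $x\in[1/\sqrt2,1]$ [GM1, GL], and in the rectangle of [GHZ]. For $n=2$ and $x\in[1/\sqrt2,1]$, convergence of the height function to the Gaussian free field was obtained in [O]. These results leave a gap on both sides of $x_c(n)$.

Finite-range perturbations of the Ising model have been treated by fermionic renormalisation [GGM]. The weight $n^{\ell(\omega)}$ is not of this kind: it acts at all scales and is expected to change the exponents.

### 1.3 Relation between the loop O(n) model and the Ising model

Let $V$ be a local function and $B$ a ball. To first order, adding $V-E[V\mid B^c]$ to the Hamiltonian does not change the law outside $B$. We integrate this observation into a flow, in the spirit of Wegner's redundant perturbations [We]. The flow shows that the model in which only loops of size at most $r$ have weight $n$ is an Ising model, altered in sparse random balls and perturbed by one small interaction at scale $r$.

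The linearised evolution of that interaction has a single expanding direction. We prove this for the Ising model with fermions, and transfer it to the loop model by converting an annulus back into an Ising model.

Three other ideas are borrowed. Arm events with random holes are treated as in [BN]. The colouring of loops comes from [CM] and is used as in [GM1, GM2, GHZ]. The cylinder identity of Section 5.2 is a variant of the one in [DS]; its special loop weight is known in physics [J].

Two published results are used slightly beyond their letter: Wu's four-arm bound, on the triangular lattice, and the estimates of [DGPS], with locally uniform constants and with the FKG inequality on a cylinder. Both uses are flagged where the results are stated.

**Structure of the paper.** Section 2 concerns the Ising model. Section 3 contains the renormalisation. Section 4 shows that at most one edge-weight is critical. The theorems are proved in Section 5.

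**Notation.** The faces of $\mathbb H$ form the triangular lattice $\mathbb T$. A spin configuration $\sigma\in\{\pm1\}^{\mathbb T}$ defines a loop configuration $\omega$ by its domain walls. We write $\mu^\tau_\Lambda$ for the spin measure in $\Lambda$ with boundary conditions $\tau$. Set $x_*=x_c(1)=1/\sqrt3$.

Write $\Lambda_r(z)=z+\Lambda_r$, and $D^d$ for the $d$-neighbourhood of a set $D$. The number of strands crossing $\Lambda_R(z)\setminus\Lambda_r(z)$ is $\mathcal N_z(r,R)$; it is even. Let $\varepsilon_z$ be half the number of edges of $\omega$ around the face $z$. A function is *even* if it is invariant under the global spin flip. It is *symmetric* if it is also invariant under the rotation by $2\pi/3$ about the origin. Set $\operatorname{osc}f=\sup f-\inf f$. Radii are rounded tacitly.

On the torus of sides $L$ and $M$, let $Z^{\rm per}$ and $Z^{\rm anti}$ be the partition functions with spins periodic and antiperiodic, respectively, along the side $L$. We call these the two *sectors*. For $M=L$, set
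$$O_L(n,x)=\log\frac{Z^{\rm anti}}{Z^{\rm per}},\qquad \phi_L(f)=E^{\rm anti}f-E^{\rm per}f,$$
so that $x\,\partial_xO_L=L^2\phi_L(\varepsilon_0)$. Finally, define
$$\mathsf s(L)=\lim_{M\to\infty}\frac LM\log\frac{Z^{\rm per}}{Z^{\rm anti}}.$$

## 2 The case n = 1

In this section $n=1$ and the edge-weight is denoted by $y$.

### 2.1 Known estimates

The first two facts follow from the exact solution on the torus [H, FF].

**(I1)** There is $c>0$ such that, for $L$ large and $0<L|y-x_*|\le c$,
$$c\le\frac{O_L(1,y)-O_L(1,x_*)}{L(y-x_*)}\le\frac1c .$$

**(I2)** Let $y\to x_*$. If $L(y-x_*)\to-\infty$, then $\mathsf s(L)\to\infty$. If $L(y-x_*)\to+\infty$, then $\mathsf s(L)\to0$.

The next fact consists of the critical and near-critical crossing estimates for the FK representation and their usual mixing consequence [DHN, DGP, P].

**(I3)** At $y=x_*$, the probability that a wired annulus has an open FK crossing tends to $0$ as its aspect ratio grows, uniformly in its size. If $x_*<y\le1$ and $r(y-x_*)\to\infty$, then the partition function of an annulus of inner radius $r$ and fixed aspect ratio factorises, up to a factor $1+o(1)$, into a function of the inner boundary spins and a function of the outer ones.

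**(I4)** At $y=x_*$, for any boundary conditions on the annulus, $P(\mathcal N_0(r,R)\ge4)\le C(r/R)^{5/2}$.

The exact exponent in (I4) is $21/8$ [Wu]. That paper is written for the square lattice. Its inputs are convergence to $\mathrm{SLE}_3$ and crossing estimates, which hold on isoradial graphs [CS, CDHKS, P].

### 2.2 One relevant direction

Let $y=x_*$ and write $\langle\cdot\rangle$ for the measure in $\Lambda_{2R}$ with plus boundary conditions. For a non-zero even function $\psi\ge0$ of the spins in $\Lambda_r$, set $I(\psi,\tau)=\mu^\tau_{\Lambda_R}(\psi)/\langle\psi\rangle$.

**Proposition 2.1.** *There is $C$ such that, for $R\ge Cr$ and all $\psi$ and $\tau$,*
$$|I(\psi,\tau)-1|\le Cr/R.$$
*Moreover, there are functions $a$ and $b$, with $b$ even, $|a|\le C$ and $|b|\le Cr/R$, such that for symmetric $\psi$*
$$|I(\psi,\tau)-1-a(\psi)b(\tau)|\le C(r/R)^3+o(1).$$
*The $o(1)$ is uniform as $r\to\infty$ with $R/r$ bounded.*

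*Proof.* **Step 1: reduction to ferromagnets.** Let $\lambda$ be a large absolute constant. An inner environment $\alpha$ is a choice of edge-weights in $[0,1]$ inside $\Lambda_{\lambda r}$. An outer environment $\beta$ is such a choice outside $\Lambda_{R/\lambda}$. Set $I(\alpha,\beta)=Z_{\alpha\beta}Z/(Z_\alpha Z_\beta)$, where the indices list the environments in use. We claim that
$$I(\psi,\tau)=\iint I(\alpha,\beta)\,\mathfrak m_\psi(d\alpha)\,\mathfrak m_\tau(d\beta)\tag{2.1}$$
for signed measures of total mass $1$ and total variation at most $C$.

By convexity, we may assume that $\psi$ prescribes the spins in $\Lambda_r$ up to a global flip. Pass to the FK representation in $\Lambda_{\lambda r}\setminus\Lambda_r$. Consider an FK configuration compatible with $\psi$, with $N$ clusters crossing this annulus. Seen from outside, $\psi$ only prescribes whether consecutive crossing clusters have equal or opposite spins.

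Writing $1_{\ne}=1-1_{=}$ gives at most $2^N$ signed terms. In each term some consecutive clusters are joined, which can be done by opening edges along the inner boundary. Each term is thus an environment. Its weight is at most $2^N$ times the weight of the configuration in the FK model with $\Lambda_r$ wired, with equality when $N=0$.

Condition this FK model on compatibility with $\psi$, which is a decreasing event. By (I3) and an exploration of the crossing clusters, $P(N\ge j)\le8^{-j}$ for $\lambda$ large. The total variation is therefore at most $E[4^N]/P(N=0)\le C$. The same argument applies to $\tau$, and (2.1) follows. If $\psi$ is symmetric, we may average $\mathfrak m_\psi$ over rotations. By continuity, we may assume that all edge-weights lie in $(0,1)$.

**Step 2: a bound on fermions.** We use the following facts about planar ferromagnetic Ising models.

- The partition function is proportional to the Pfaffian of a real antisymmetric matrix $\mathsf A$, indexed by corners, with local entries. Up to a fixed local correction, $G=\mathsf A^{-1}$ is the Kadanoff–Ceva fermion correlator [CCK].
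- Away from $c_0$, the function $X=G(\cdot,c_0)$ solves the propagation equation. The associated function $H_X$, whose increments are $X(c)^2$, satisfies the maximum principle [C, Section 2].
- Where the weights are critical, $X(c)=\operatorname{Re}(\bar\eta_cF)$ with $F$ s-holomorphic and $\eta_c$ the Dirac spinor. At distance $d$ from the boundary of such a region, $|F|^2\le C\operatorname{osc}(H_X)/d$. Bounded s-holomorphic functions have holomorphic subsequential limits, and the full-plane kernel satisfies $G_\infty(c,c_0)=O(1/|c-c_0|)$ [CS].

Suppose that the weights are critical within distance $d$ of $c_0$ and arbitrary elsewhere. Let $m$ be the oscillation of $H_X$ outside the ball of radius $\epsilon d$ around $c_0$. On the circle of radius $d/2$ we have $|X|\le C\sqrt{m/d}$. As $X-G_\infty$ is regular inside this circle, it is bounded there by $C\sqrt{m/d}+C/d$.

Now sum the increments of $H_X$ along the circle of radius $\epsilon d$, and use the maximum principle outside it. This gives $m\le C\epsilon m+C/(\epsilon d)$. Taking $\epsilon$ small, we find $m\le C/d$.

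Write $G$ for the kernel with no environment, and set $\Gamma_\alpha=G_\alpha-G$ and $\Gamma_\beta=G_\beta-G$. It follows that
$$|\Gamma_\beta|\le C/R\ \text{ on }\Lambda_{R/4\lambda},\qquad|\Gamma_\alpha|\le C/r\ \text{ on }\Lambda_{5\lambda r}\setminus\Lambda_{2\lambda r},\tag{2.2}$$
where both arguments range over the indicated set.

**Step 3: a determinant.** Let $\mathsf D=\mathsf A_\alpha-\mathsf A$ and $\mathsf T=\mathsf D(1+G\mathsf D)^{-1}$. Then $\Gamma_\alpha=-G\mathsf TG$ and $I(\alpha,\beta)^2=\det(1+\Gamma_\beta\mathsf T)$.

Let $\chi$ be a cut-off with gradient $O(1/r)$, equal to $1$ on $\Lambda_{3\lambda r}$ and to $0$ outside $\Lambda_{4\lambda r}$. Set $J=\mathsf A\chi-\chi\mathsf A$. Since $\chi\mathsf A\Gamma_\beta=0$, we have $\chi\Gamma_\beta\chi=-GJ\Gamma_\beta JG$. Hence
$$I(\alpha,\beta)^2=\det(1+\mathsf M),\qquad\mathsf M=J\Gamma_\beta J\Gamma_\alpha .$$
The operator norm of $J$ is $O(1/r)$. By (2.2), the Hilbert–Schmidt norms of $\Gamma_\beta$ and $\Gamma_\alpha$ on the support of $J$ are $O(r^2/R)$ and $O(r)$. So $\mathsf M$ has trace norm $O(r/R)$, which proves the first claim.

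**Step 4: expansion.** By (2.2) and compactness, $R\,\Gamma_\beta(c,c')$ equals, up to $o(1)$,
$$\operatorname{Re}\big[\bar\eta_c\bar\eta_{c'}F_1(z,z')+\bar\eta_c\eta_{c'}F_2(z,\bar z')\big].$$
Here $z$ and $z'$ are the positions of the corners divided by $R$, and $F_1$ and $F_2$ are bounded and holomorphic. Taylor expansion gives $\mathsf M=\mathsf M_0+\mathsf M_1+O((r/R)^3)+o(1)$ in trace norm, with $\mathsf M_1=O((r/R)^2)$.

By antisymmetry, the constant term of the expansion is a multiple of $\operatorname{Im}(\bar\eta_c\eta_{c'})$. Thus $\mathsf M_0$ is a product of two antisymmetric matrices, one of rank at most two, and $\operatorname{tr}\mathsf M_0^2=\frac12(\operatorname{tr}\mathsf M_0)^2$. Expanding the logarithm of the determinant,
$$I(\alpha,\beta)=1+\tfrac12\operatorname{tr}\mathsf M_0+\tfrac12\operatorname{tr}\mathsf M_1+O((r/R)^3)+o(1).$$
The term $\operatorname{tr}\mathsf M_0$ is a function of $\alpha$ times a function of $\beta$. The linear terms of the expansion are $\bar\eta_c\bar\eta_{c'}(z-z')$, $\bar\eta_c\eta_{c'}z$ and their conjugates. A rotation by $\vartheta$ multiplies them by $e^{\pm2i\vartheta}$ or $e^{\pm i\vartheta}$. They therefore disappear when $\alpha$ is averaged over rotations by multiples of $2\pi/3$. We conclude using (2.1). ∎

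## 3 Removing the loop weights

### 3.1 Scales and interactions

We fix, in this order, a large integer $K$, a large integer $r_0$ and a small $\theta>0$. Set $r_k=r_0K^k$ and $L_k=100r_k$. Constants $c$ and $C$ are absolute, while $C_*$ may depend on $K$ and $r_0$.

Let $1\le n\le2$ and $t=\log n$. Besides $x\in[\frac12,1]$, we fix a *reference* Ising edge-weight $y\in[\frac12,1]$, and set $\kappa=t+|x-y|$. An interaction $H$ gives the weight $e^H$ to a configuration. Define the finite-range interactions
$$H_0=|\omega|\log y,\qquad H_k=|\omega|\log x+t\,\#\{\text{loops of diameter}\le r_k\}\quad(k\ge1).$$
Note that $H_k$ does not depend on $y$ for $k\ge1$.

Write $H_{k+1}-H_k=\sum_z\Phi_{k,z}$ by spreading the contribution $t$ of each loop evenly over the faces within distance $r_{k+1}$ of it. The function $\Phi_{0,z}$ also contains $\varepsilon_z\log(x/y)$. Each $\Phi_{k,z}$ depends only on $\Lambda_{3r_{k+1}}(z)$. We have $\Phi_{k,z}\ge0$ for $k\ge1$, and $|\Phi_{0,z}|\le C_*\kappa$.

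A measure is *of class $k$* if its weights are $x^{|\omega|}\prod_\ell\mathsf n(\ell)$, where $\mathsf n(\ell)\in[1,n]$ for every loop and $\mathsf n(\ell)=n$ for loops of diameter at most $r_k$. The boundary conditions are arbitrary and may come from the plane or from a torus. The class is stable under conditioning and contains the $O(n)$ model. We will propagate the following bound.

**(M$_k$)** Every measure of class $k$ in $\Lambda_{r_k/3}(z)$ satisfies $E\,\mathcal N_z(r_{k-1},r_k/3)\le20r_0$.

The bound (M$_1$) is trivial.

**Lemma 3.1.** *Assume* (M$_k$). *Under a measure of class $k$ in a volume containing $D^{r_k}$, the expected number of loops of diameter larger than $r_k$ that touch $D$ is at most $C_*|D^{r_k}|/r_k^2$. Resetting their weights to $1$ gives a measure that is Gibbs for $H_k$ in $D$. This changes the measure in total variation, and the logarithm of the partition function, by at most $C_*t|D^{r_k}|/r_k^2$.*

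*Proof.* Cover $D$ by balls of radius $r_{k-1}$. A large loop that touches one of them crosses the corresponding annulus. For the last claim, interpolate linearly between the logarithms of the two sets of weights. All intermediate measures are of class $k$. ∎

### 3.2 One scale

*Tiles of level $k$* are the rhombi of side $20r_k$ in nested grids. A *polymer rooted at $z$* is a finite connected set $X$ of tiles that contains the $3\times3$ block $X_z$ centred on the tile of $z$. We consider families of functions with expansions $F_z=\sum_XF_{z,X}$, where $F_{z,X}$ is even and depends on the spins in $X$. Set
$$\|F\|_{k,a}=r_k^2\sum_X|X|e^{a|X|}\sup_z\|F_{z,X}\|_\infty,$$
where $X$ is positioned relative to the tile of $z$.

We construct families $W_k=(W_{k,z})_z$ inductively, starting from $W_0=0$. The function $W_{k,z}$ will be the translate of a symmetric function $W_{k,0}$. Set
$$w_k=\|W_k\|_{k,2},\qquad\nu_k=K^2w_k+C_*\kappa,$$
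and write $\bar w_k$ and $\bar\nu_k$ for the maxima over levels $j\le k$.

Regroup $W_k$ into tiles of level $k+1$. A polymer with fewer than $K$ tiles is absorbed in $X_z$, and a polymer with $m$ tiles gives one with at most $9+Cm/K$ tiles. Therefore
$$\|W_k\|_{k+1,3}\le CK^2w_k,\quad\text{and the terms }X\ne X_z\text{ contribute at most }e^{-K/2}w_k.\tag{3.1}$$

Let $V_z=\Phi_{k,z}+W_{k,z}$ and $B_z=\Lambda_{10r_{k+1}}(z)$. For $S\subset\mathbb T$ and $s\in[0,1]$, consider
$$\mathcal H^s=H_k-\sum_zW_{k,z}+\sum_z(s_zV_z-U_z^s),\qquad\frac{d}{ds}U^s_z=1_{z\in S}\,E^s[V_z\mid B_z^c].\tag{3.2}$$
Here $E^s$ is the Gibbs kernel of $\mathcal H^s$, and $s_z=s$ for $z\in S$. Thus
$$\frac d{ds}\mathcal H^s=\sum_{z\in S}\big(V_z-E^s[V_z\mid B_z^c]\big).\tag{3.3}$$

In the *forward* flow, $U^0=0$ and $s_z=0$ outside $S$. The *homogeneous* flow is the forward flow with $S=\mathbb T$. We define $W_{k+1}$ to be its final value $U^1$, minus a constant chosen to minimise $w_{k+1}$. The homogeneous flow thus leads from $H_k-\sum W_{k,z}$ to $H_{k+1}-\sum W_{k+1,z}$. In the *backward* flow, $U^1$ is that of the homogeneous flow and $s_z=1$ outside $S$.

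Let $\mathsf E^s_z$ be the Gibbs kernel in $B_z$ of the finite-range interaction $H_k+\sum_{z'}s_{z'}\Phi_{k,z'}$.

**Lemma 3.2.** *Assume* (M$_k$) *if $k\ge1$, and assume that $\nu_k$ is less than a small absolute constant.*

1. *The flows exist and satisfy $\|U^s\|_{k+1,1}\le C\nu_k$. Also $w_{k+1}\le C\nu_k$.*
2. *If $X\subset S$, then $U^s_{z,X}$ is the same as in the homogeneous flow.*
3. *The sums $U^s_z$ do not depend on the grids, and so inherit the symmetries of $S$.*
4. *With $\mathsf E^s_0$ taken from the homogeneous flow,*
$$w_{k+1}\le Cr_{k+1}^2\sup_s\operatorname{osc}\mathsf E_0^s[W_{k,0}]+Ce^{-K/2}w_k+C\nu_k^2+C_*\kappa .$$

*Proof.* Let $Y_z$ be the sum of the terms of $\sum_{z'}\big((1-s_{z'})W_{k,z'}+U^s_{z'}\big)$ whose polymer meets $X_z$. Then
$$E^s[V_z\mid B_z^c]=\mathsf E_z^s[V_ze^{-Y_z}]\big/\mathsf E_z^s[e^{-Y_z}].\tag{3.4}$$

Consider first the forward flow. Multiply expansions by taking unions of polymers. With the norm
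$$|F|=\sum_X\sup_{s,z}e^{(3-s)(|X|-9)}\|F^s_{z,X}\|_\infty,$$
they form a Banach algebra. The kernel $\mathsf E^s_z$ acts on it as a contraction, since it only creates dependence on $X_z$. For $k\ge1$ this kernel is of class $k$, so Lemma 3.1 gives $\mathsf E^s_z|\Phi_{k,z}|\le C_*\kappa/r_{k+1}^2$. For $k=0$ the same bound is trivial. Together with (3.1), this shows that $F\mapsto\mathsf E^s_z[V_zF]$ has norm at most $C\nu_k/r_{k+1}^2$.

Give the unknown $U$ the norm
$$[U]=r_{k+1}^2\sum_X|X|\sup_{s,z}e^{(3-s)|X|}\|U^s_{z,X}\|_\infty.$$
At most $Cr_{k+1}^2|X|$ roots give a polymer of a given shape $X$ that meets $X_z$. Hence $|Y|\le C(\nu_k+[U])$. While this is small, (3.4) has norm at most $C\nu_k/r_{k+1}^2$, and it is Lipschitz in $U$ with a constant of the same order.

Integration in time restores the factor $|X|$, because $\int_0^se^{-(s-s')|X|}ds'\le1/|X|$. The integral form of (3.2) is therefore a contraction on the ball $[U]\le C\nu_k$. For the backward flow, apply the same argument to $U^1-U^s$, with $1+s$ in place of $3-s$. This proves (1).

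The coefficient of $X$ in (3.4) involves only polymers contained in $X$ and clocks $s_{z'}$ with $z'\in X$. So the coefficients with $X\subset S$ solve the same closed system as in the homogeneous flow, which gives (2). The sums of the Picard iterates do not depend on the grids, which gives (3).

Finally, the terms of $U^1$ with $X\ne X_z$ come either from $Y_z$ or from the tail in (3.1). Their norm is at most $C\nu_k^2+Ce^{-K/2}w_k$. Up to these terms and a constant, the remaining coefficient is bounded by $\operatorname{osc}U_0^1$. Using (3.4) once more gives (4). ∎

### 3.3 Surgery

We say that an interaction *is $H$ in $D$* if it differs from $H$ only by terms that do not meet $D$.

**Lemma 3.3.** *Suppose that $W_1,\dots,W_k$ have been constructed. Let $d\ge Cr_k$. Let $D$ be a finite subset of $\mathbb T$, or of a torus whose sides are multiples of $20r_k$ and at least $10d$. Set $\epsilon=C\bar\nu_k|D^d|/r_k^2$. There are even interactions $H^\downarrow$ and $H^\uparrow$, of range at most $d$, with the following properties.*

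1. *$H^\downarrow$ is $H_0$ in $D$ and $H_k$ outside $D^d$. Conversely, $H^\uparrow$ is $H_k$ in $D$ and $H_0$ outside $D^d$. If $D$ is a ball around the origin, an annulus around it, or the complement of such a ball, they are rotation invariant.*
2. *For all boundary conditions on $D^d$ and in both sectors, the partition functions of $H^\downarrow$ and $H_k$ agree up to a fixed constant and a factor $e^{\pm\epsilon}$. The same holds for $H^\uparrow$ and $H_0$.*
3. *Let $\sigma'$ be sampled from $H^\downarrow$ in a volume containing $D^d$. Independently, sample a Poisson process of holes $\Lambda_{10r_j}(z)$, $1\le j\le k$, of intensity $C\bar\nu_kr_j^{-2}$ for each $z$. There is a sample $\sigma$ of $H_k$ which, with probability at least $1-\epsilon$, agrees with $\sigma'$ outside the holes.*
4. *If $D$ is the whole torus, let $\tilde W_k$ be $W_k$ without its terms of diameter larger than $d/10$. The partition functions of $H_0$ and $H_k-\sum_z\tilde W_{k,z}$ agree as in (2), with $\epsilon$ replaced by $\epsilon e^{-cd/r_k}$.*

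*Proof.* Consider a flow in a finite volume that contains all the balls $B_z$, $z\in S$. Each term of (3.3) has mean zero given the outside of its ball. So the partition function is constant in $s$, for all boundary conditions and in each sector. The measure $\mu_s$ therefore evolves by
$$\frac d{ds}\mu_s=\sum_{z\in S}\big(V_z-E^s[V_z\mid B_z^c]\big)\mu_s.$$

At level $j$, the sign of $\Phi_{j,z}$ and the bounds of the previous proof give $E^s[V_z\mid B_z^c]-V_z\le\lambda:=C\nu_j/r_{j+1}^2$. Thus the evolution is realised by a Markov process. At rate $\lambda$, it resamples $B_z$ from the probability measure
$$\big(1+\lambda^{-1}(V_z-E^s[V_z\mid B_z^c])\big)\,\mu_s(\,\cdot\mid B_z^c).$$
Its Poisson clocks are independent of the initial configuration.

To construct $H^\downarrow$, set $d_j=2^{j-k}d$. First add $-W_{k,z}$ to $H_k$ for $z\in D^{3d/4}$, which costs at most $\epsilon$ in supremum norm. Then, for $j=k-1,\dots,0$, add the increment of the backward flow of level $j$ with $S=D^{d_j}$. At stage $j$, discard the polymers of diameter larger than $d_j/10$.

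By Lemma 3.2(2), at the start of stage $j$ the interaction near $D^{d_j}$ is $H_{j+1}-\sum W_{j+1,z}$, up to discarded terms. The flow of level $j$ therefore applies. The discarded terms, and the errors they cause in (3.3), have supremum norm at most
$$C\bar\nu_k\,|D^d|\,r_{j+1}^{-2}\,e^{-cd_j/r_{j+1}} .$$
Since $d_j/r_{j+1}\ge\frac12(K/2)^{k-1-j}d/r_k$, these errors sum to at most $\epsilon e^{-cd/r_k}$. The truncated terms are small enough to make sense on the torus.

After the last stage the interaction is $H_0$ in $D$. This gives (2) and (4). Running the stages in the opposite order gives (3).

For $H^\uparrow$, start from $H_0$ and use the forward flows with $S=D^{d-d_j}$, for $j=0,\dots,k-1$. Then drop the terms $W_{k,z}$.

Without truncation, both constructions have the symmetries of $D$. Averaging over rotations therefore changes them by at most $\epsilon$. ∎

### 3.4 Four arms

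A *filling* is any spin configuration that agrees with $\sigma'$ outside the holes.

**Lemma 3.4.** *Let $\sigma'$ be a critical Ising configuration in $\Lambda_R\setminus\Lambda_r$, with any boundary conditions. Independently, sample holes of radii $\rho_j=10r_j$, $j\le k$, with intensities $\lambda\rho_j^{-2}$. If $\lambda$ is less than an absolute constant and $r\ge\rho_k$, then some filling has $\mathcal N_0(r,R)\ge4$ with probability at most $C(r/R)^{12/5}$.*

*Proof.* Let $p_j(r,R)$ be this probability, maximised over boundary conditions, when only holes of levels at most $j$ are used. For large absolute constants $K_1$ and $C_1$, we prove by induction on $r$ that
$$p_j(r,K_1r/2)\le K_1^{-12/5}\qquad\text{whenever }r\ge C_1\rho_j.\tag{3.5}$$
Annuli separated by more than $2\rho_j$ meet independent sets of holes. So (3.5), up to a given scale, yields the bound of the lemma up to that scale.

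Let $A$ be an annulus and $d_i=r^{9/10}\rho_i^{1/10}$. Suppose that a filling of the holes of levels at most $i$ has four crossings of $A$. Take a minimal set of holes of level $i$ which, together with the lower levels, allows such a filling.

Consider a hole of this set, centred at $z$, with $\Lambda_{d_i}(z)\subset A$. By minimality, changing the filling inside this hole can reduce the number of crossings. So it changes the connections induced by $\Lambda_{d_i}(z)$ on its boundary. This requires $\mathcal N_z(\rho_i,d_i)\ge4$.

If there is no such hole, then the holes of levels less than $i$ allow four crossings of the annulus $A$ shrunk by $d_i+2\rho_i$ on both sides.

Apply this for $i=j,\dots,1$. For $C_1$ large, the total shrinking is at most $r$. By (I4), the Mecke formula and the induction hypothesis,
$$p_j(r,K_1r/2)\le CK_1^{-5/2}+C(K_1,C_1)\,\lambda\sum_{i\le j}\Big(\frac r{\rho_i}\Big)^2\Big(\frac{\rho_i}{d_i}\Big)^{12/5}.$$
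The summand equals $(\rho_i/r)^{4/25}$, so the sum is bounded. Choosing $K_1$ large and then $\lambda$ small gives (3.5). ∎

### 3.5 Transfer of the Ising estimates

In this subsection, $Q_R$ is the Gibbs kernel of $H_k$ in $\Lambda_R$, and $\phi_{k+i}$ is the functional $\phi_{L_{k+i}}$ computed with $H_k$.

**Proposition 3.5.** *Let $y=x_*$ and $k\ge1$. Assume* (M$_j$) *for $j\le k$, $\bar w_k\le\theta$ and $\kappa\le\theta$. Let $r_k\le r\le R\le L_{k+2}$.*

**(a)** *Every measure of class $k$ in $\Lambda_R$ satisfies $P(\mathcal N_0(r,R)\ge4)\le C(r/R)^{12/5}$. Moreover,* (M$_{k+1}$) *holds.*

**(b)** *For even $f$ depending on $\Lambda_r$, we have $\operatorname{osc}Q_Rf\le C(r/R)\operatorname{osc}f$.*

**(c)** *Let $K^{1/10}\le m\le K^{1/2}$. For symmetric $f$ depending on $\Lambda_{mr_k}$, and for $i=1,2$,*
$$K^{i-1}|\phi_{k+i}(f)|\ge c\operatorname{osc}Q_{r_{k+1}}f-C(m/K)^3\operatorname{osc}f .$$

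*Proof.* Choose $r_0$ large and $\theta$ small, so that the errors in Proposition 2.1 and Lemmas 3.1 and 3.3 are at most $K^{-20}$ at these scales. We may assume that $r/r_k$ and $R/r$ exceed a large absolute constant.

**(a)** By Lemma 3.1, we may assume that the measure is Gibbs for $H_k$ in $\Lambda_{R/2}$. Apply Lemma 3.3(3) with $D=\Lambda_{R/4}$, and then Lemma 3.4.

For (M$_{k+1}$), cover the circle of radius $2r_k$ by $CK$ balls $\Lambda_{r_{k-1}}(z)$. Then
$$\mathcal N_0(r_k,r_{k+1}/3)\le2+1_{\{\mathcal N_0(3r_k,r_{k+1}/3)\ge4\}}\sum_z\mathcal N_z(r_{k-1},r_k/3).$$
The indicator is measurable outside each $\Lambda_{r_k/3}(z)$. The expectation is thus at most $2+CK^{-7/5}\cdot20r_0\le20r_0$.

**(b)** Apply Lemma 3.3 with $D=\Lambda_{R-2r}\setminus\Lambda_{3r}$ and $d=r$. By part (2) of that lemma, we may replace $H_k$ by $H^\downarrow$. Inside $\Lambda_{R/2}$, the interaction $H^\downarrow$ is the Ising interaction with an additional positive symmetric weight $\psi$ on $\Lambda_{3r}$. For $1\le f\le2$, the conditional expectation of $f$ given the spins $\tau$ outside $\Lambda_{R/2}$ is
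$$\frac{\langle\psi f\rangle}{\langle\psi\rangle}\cdot\frac{I(\psi f,\tau)}{I(\psi,\tau)}.\tag{3.6}$$
Proposition 2.1 gives (b). The same argument applies to any even $f\ge0$, and shows:

(b′) $\sup Q_Rf\le C\inf Q_Rf$ when $R\ge Cr$.

**(c)** Take $r=mr_k$ and $R=r_{k+1}$. For symmetric $f$, the quantity (3.6) is within $C(m/K)^3$ of a linear combination of $1$ and $b/(1+a(\psi)b)$. Average over $\tau$. We obtain an even function $e$ on $\Lambda_{2R}$ such that every $Q_Rf$ is within $C(m/K)^3\operatorname{osc}f$ of the span of $1$ and $e$. Normalise so that $\operatorname{osc}e=1$.

By (b), $|\phi_{k+i}(h)|\le CK^{1-i}\operatorname{osc}h$ for even $h$ on $\Lambda_{2R}$. It therefore suffices to prove that $|\phi_{k+i}(e)|\ge cK^{1-i}$. For this, it is enough to find a symmetric $f^*$ on $\Lambda_{Cr_k}$ with
$$\operatorname{osc}f^*\le C,\qquad|\phi_{k+i}(f^*)|\ge cK^{-i}.\tag{3.7}$$
Indeed, $\operatorname{osc}Q_Rf^*\le C/K$ by (b), while $(m/K)^3\le K^{-3/2}$.

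Let $r'=Cr_k$. Apply Lemma 3.3 on the torus of side $L_{k+i}$, with $D$ the complement of $\Lambda_{r'}$ and $d=r'/2$. Let $f_0$ be the Ising conditional expectation of $r'\varepsilon_0$ given the outside of $\Lambda_{r'/4}$. By Proposition 2.1, $|f_0|\le C$ after subtracting a constant. By (I1), the Ising expectations of $f_0$ in the two sectors differ by at least $cK^{-i}$. By Lemma 3.3(2), so do its expectations under $H^\uparrow$.

Now $\psi'=e^{H^\uparrow-H_k}$ is a positive symmetric function on $\Lambda_{r'}$. Set $f_1=Q_{Cr'}\psi'$ and $f_2=Q_{Cr'}(\psi'f_0)$. By (b′), we may normalise $\psi'$ so that $1\le f_1\le C$ and $|f_2|\le C$. In each sector, the $H^\uparrow$-expectation of $f_0$ is $Ef_2/Ef_1$, with $E$ referring to $H_k$. Hence one of $f_1$ and $f_2$ satisfies (3.7). ∎

Call $(n,x)$ *$k$-regular* if (M$_j$) and (a)–(c) hold at all levels $j\le k$. This notion does not involve the reference $y$.

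## 4 A trichotomy theorem

Let $\gamma(r)$ be the largest total variation distance between the restrictions to $\Lambda_r$ of two $O(n)$ measures $\mu^\tau_{\Lambda_{2r}}$.

**Theorem 4.1.** *For every $\epsilon>0$ there are $\delta>0$ and relatively open subsets $\mathcal U^-$ and $\mathcal U^+$ of $[1,1+\delta]\times[x_*-\delta,x_*+\delta]$ with the following properties.*

1. *At each point of $\mathcal U^-$, we have $\mathsf s(L)\ge1/\epsilon$ for some $L\ge1/\epsilon$.*
2. *At each point of $\mathcal U^+$, there is $L\ge1/\epsilon$ such that $\mathsf s(L)\le\epsilon$ and $\gamma(r)\le\epsilon$ for $L\le r\le L/\epsilon$.*
3. *For each $n$, at most one $x$ gives a point outside $\mathcal U^-\cup\mathcal U^+$. Such a point is $k$-regular for all $k$.*

### 4.1 The torus detects the expanding direction

Set $\Delta_k=O_{L_k}(n,x)-O_{L_k}(1,y)$.

**Lemma 4.2.** *Suppose that $(n,x)$ is $k$-regular, and that $\bar w_k\le\theta$ and $\kappa\le\theta$ for the reference $y$. Then, for $i=1,2$,*
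$$w_{k+1}+|\Delta_{k+1}|\le CK^{1-i}|\Delta_{k+i}|+K^{-1/2}\bar w_k+C_*\kappa.\tag{4.1}$$
*Moreover, $|\Delta_{k+1}|\le CK^2\bar w_k+C_*\kappa$.*

*Proof.* Let $m=K^{1/10}$, and let $g$ be the average of $W_{k,0}$ over uniformly random spins outside $\Lambda_{mr_k}$. Then $g$ is symmetric, and
$$\operatorname{osc}g\le Cw_k/r_k^2,\qquad\|W_{k,0}-g\|_\infty\le Ce^{-cm}w_k/r_k^2 .$$
Write $\mathsf e$ for any quantity bounded by $CK^{-7/10}\bar w_k+C_*\kappa$. For $\theta$ small, this includes $C_*\bar w_k^2$.

Work on the torus of side $L_{k+i}$. By Lemma 3.1, replacing the $O(n)$ model by $H_k$ changes $O_{L_{k+i}}$ by $\mathsf e$. By Lemma 3.3(4), the value of $O_{L_{k+i}}$ for $H_k-\sum_z\tilde W_{k,z}$ is $O_{L_{k+i}}(1,y)+\mathsf e$. Expanding to first order in $\tilde W_k$ gives
$$\Delta_{k+i}=L_{k+i}^2\,\phi_{k+i}(g)+\mathsf e .$$

Let $q=r_{k+1}^2\operatorname{osc}Q_{r_{k+1}}g$. The display gives $|\Delta_{k+1}|\le Cq+\mathsf e$, and hence the last claim. The kernels $\mathsf E_0^s$ are of class $k$, so Lemmas 3.1 and 3.2(4) give $w_{k+1}\le Cq+\mathsf e$. Finally, Proposition 3.5(c) gives $q\le CK^{1-i}|\Delta_{k+i}|+\mathsf e$. ∎

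**Lemma 4.3.** *Let $(n,x)$ be close enough to $(1,x_*)$. If it is $k$-regular, then $|\partial_xO_{L_{k+1}}(n,x)|\ge2^k$.*

*Proof.* Let $u_j$ be the $O(n)$ conditional expectation of $\varepsilon_0$ given the outside of $\Lambda_{10r_j}$. Let $a_j$ be its oscillation over the boundary conditions that arise on tori. Let $b_j=|\phi_{L_j}(\varepsilon_0)|$, computed in the $O(n)$ model, and note that $b_j\le a_j$. We prove, for a small absolute $c_1$, that
$$Kb_{j+1}\ge c_1a_j\qquad\text{for }1\le j\le k+1.\tag{4.2}$$
For $j=1$, this holds with a margin at $(1,x_*)$, by (I1) and Proposition 2.1. It holds nearby by continuity.

Assume (4.2) for some $j\le k$, and subtract a constant so that $0\le u_j\le a_j$. The function $u_j$ depends on the outside only through the strands that enter $\Lambda_{10r_j}$ and the way they are paired. On the event $\mathcal N_0(10r_j,R)\le2$, this pairing is determined by $\Lambda_R$. So
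$$g_1=u_j1_{\{\mathcal N_0(10r_j,\sqrt Kr_j)\le2\}},\qquad g_2=u_j1_{\{\mathcal N_0(10r_j,r_{j+1}/2)\le2\}}$$
are local symmetric functions.

Use Proposition 3.5 at level $j$, with Lemma 3.1 to pass between the $O(n)$ model and $H_j$. By (a),
$$a_{j+1}\le\operatorname{osc}Q_{r_{j+1}}g_1+CK^{-6/5}a_j.$$
Again by (a), the contribution of $u_j-g_2$ to $b_{j+2}$ is at most $CK^{-12/5}a_j$. Also $|Q_{r_{j+1}}(g_2-g_1)|\le CK^{-6/5}a_j$, so by (b) the contribution of $g_2-g_1$ is at most $CK^{-11/5}a_j$. Applying (c) to $g_1$, we find
$$Kb_{j+2}\ge c\,a_{j+1}-CK^{-6/5}a_j .$$
By (4.2), $a_j\le Ka_{j+1}/c_1$. If $c_1\le c/2$ and $K$ is large, this proves (4.2) for $j+1$.

Since $a_j\ge b_j$, we get $L_{j+1}^2b_{j+1}\ge c_1K\,L_j^2b_j$ for $j\ge2$. The lemma follows, as $L_2^2b_2\ge cL_2$. ∎

### 4.2 Proof of Theorem 4.1

Write $\Delta^*_k$ for $\Delta_k$ with reference $x_*$. We have $w_1\le C_*\kappa$. Use (4.1) with $i=1$ inductively. It gives $\eta_1>0$ such that, for $\kappa$ small and $(n,x)$ $(k-1)$-regular,
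$$\max_{2\le j\le k}|\Delta_j|\le\eta_1\quad\Longrightarrow\quad\bar w_k\le C\max_{2\le j\le k}|\Delta_j|+C_*\kappa\le\theta.\tag{4.3}$$
For the reference $x_*$, regularity need not be assumed. Proposition 3.5 supplies it at each step of the induction, up to level $k$.

Fix $\eta>0$ much smaller than $\eta_1/K^2$. Let $\mathcal U^\pm$ be the set of points for which, for some $k\ge2$,
$$|\Delta_j^*|<2\eta\ \text{ for }2\le j<k,\qquad\pm\Delta^*_k>\eta.\tag{4.4}$$
These sets are open.

**Proof of (3).** Fix $n$. Let $\mathcal J_k$ be the set of $x\in[x_*-\delta,x_*+\delta]$ with $|\Delta^*_j|\le\eta$ for $2\le j\le k$. Points of $\mathcal J_k$ are $k$-regular, so $|\partial_x\Delta^*_{k+1}|\ge2^k$ on $\mathcal J_k$ by Lemma 4.3.

By induction, each $\mathcal J_k$ is an interval, possibly empty, and the lengths tend to $0$. A point outside $\mathcal U^-\cup\mathcal U^+$ belongs to all of them.

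**Proof of (1) and (2).** Suppose that (4.4) holds. Each $\Delta^*_j$ is continuous and vanishes at $(1,x_*)$, so $k\to\infty$ uniformly as $\delta\to0$. By (4.3) and the last claim of Lemma 4.2, $|\Delta^*_k|\le CK^2\eta$. In particular, the point is $k$-regular.

By (I1), we may choose a new reference $y$ with $O_{L_k}(1,y)=O_{L_k}(n,x)$. It satisfies
$$c\eta\le\pm L_k(y-x_*)\le CK^2\eta.$$
For this reference, $\kappa\to0$ as $\delta\to0$. By (I1) again, $|\Delta_j|\le\eta_1$ for $j\le k$, so $\bar w_k\le\theta$ by (4.3).

We now improve this bound. Apply (4.1) with $i=2$ at the levels up to $k-2$, and with $i=1$ at level $k-1$. Since $\Delta_k=0$, the maximum of $w_j+|\Delta_j|$ over $2\le j\le k$ is at most half of itself plus $C_*\kappa$. Hence $\bar\nu_k\le C_*\kappa$, which tends to $0$ with $\delta$.

Take $L=AL_k$, with $A$ a large integer that depends on $\epsilon$ and $\eta$ only. On long tori of circumference $L$, Lemmas 3.1 and 3.3(2) give
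$$|\mathsf s_{n,x}(L)-\mathsf s_{1,y}(L)|\le C_*A^2\kappa .$$
As $\pm L(y-x_*)\ge c\eta A$, the bounds on $\mathsf s$ follow from (I2).

For the bound on $\gamma(r)$, use Lemma 3.1 to pass to $H_k$ in $\Lambda_{1.9r}$. Then use Lemma 3.3 to make the interaction $H_0$ in $\Lambda_{1.6r}\setminus\Lambda_{1.2r}$. The total cost is at most $C_*(A/\epsilon)^2\kappa$. By (I3), the inside of this annulus is almost independent of its outside when $A$ is large. ∎

## 5 Conclusions

### 5.1 Positive association

Let $\mathrm{Circ}_r$ be the event that a circuit of pluses in $\Lambda_{2r}$ surrounds $\Lambda_r$.

**Theorem 5.1** ([DGPS]; see also [KST] for (2)). *There is $c_0>0$ such that the following hold for $1\le n\le2$ and $\frac12\le x\le1/\sqrt n$.*

1. *The spin measures satisfy the FKG inequality and are monotone in the boundary conditions.*
2. *The infinite-volume plus measure gives $\mathrm{Circ}_r$ probability at least $c_0$ for all large $r$.*
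3. *Exactly one of the following holds.*
   - **(A1)** *Plus clusters in the minus measure have exponential tails, and the model has exponential decay.*
   - **(A2)** *$\mu^\tau_{\Lambda_{2r}}(\mathrm{Circ}_r)\ge c_0$ for all large $r$ and all $\tau$, and the model has macroscopic loops.*
4. *(A2) holds at $x=x_c(n)$.*

The dichotomy is stated in [DGPS] for fixed parameters. Its constant comes from a renormalisation inequality of the form $\alpha_{\lambda r}\le C\alpha_r^2$, as in [GM1, Theorem 4.1]. The proof of that inequality uses only (1), the symmetries and the bounded cost of local changes. The constants, including the meaning of "large $r$", are therefore uniform on the compact set above. The proof of (1) applies to any triangulation of the sphere, and we also use it on cylinders with capped ends.

Colour each loop red with probability $1/n$ and blue otherwise, independently. Given the blue loops, the red ones are the domain walls of an Ising model of *red spins*, in which all edges of $\mathbb T$ whose duals touch a blue loop are contracted. Let $\xi$ be the FK configuration of this Ising model, with the contracted edges declared open. An edge that is not contracted and does not cross a red loop is open with probability $1-x$, independently. Given $\xi$, the clusters not connected to the boundary have independent uniform red spins.

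### 5.2 The model on a cylinder

**Lemma 5.2.** *There are absolute constants $c,C>0$ such that, for $L$ large:*

1. *if* (A2) *holds, then $\mathsf s(L)\le C$;*
2. *if $x=x_c(n)$, then $\mathsf s(L)\ge c$.*

*Proof.* Consider a cylinder of circumference $L$ and height $M$, with dangling half-edges at its two ends. Let $Z$ be its partition function with empty boundary conditions. Let $Z'$ be the partition function with one additional path from bottom to top. Modifications near the ends cost a factor $C_L$ independent of $M$, so $\mathsf s(L)=\lim\frac LM\log(Z/Z')$.

**(1)** By (A2) and the FKG inequality, with probability at least $e^{-CM/L}$ both a plus path and a minus path run along the cylinder, to within distance $L$ of its ends. Some red loop then passes through vertices $p$ and $q$ near the two ends, with probability at least $e^{-CM/L}/C_L$.

Condition on the blue loops. The red loops form the even subgraph of the high-temperature Ising expansion on the rest of the hexagonal lattice. The probability that they connect $p$ to $q$ is at most the two-point function of that Ising model [GJ]. Averaging over the blue loops bounds the probability above by $C_LZ'/Z$.

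**(2)** Define $\vartheta\in[0,\pi/4]$ by $n=-2\cos4\vartheta$, and set $\tilde n=-2\cos2\vartheta=-\sqrt{2-n}$. Then $2x_c(n)\cos\vartheta=1$.

Fix a half-edge $a$ at the bottom. Consider configurations made of a self-avoiding path from $a$ to a mid-edge, together with loops disjoint from it. Give weight $x$ to each occupied vertex, $n$ to each contractible loop and $\tilde n$ to each non-contractible loop. Give weight $e^{i\vartheta}$ to each left turn of the path and $e^{-i\vartheta}$ to each right turn.

At any vertex $v$, the total weight of the configurations whose path stops just before $v$ equals that of the configurations whose path stops just after $v$. Indeed, if $v$ is free, the path can be extended in two ways, and $2x\cos\vartheta=1$. The other configurations come in triples: the path stops next to a loop through $v$, or it runs around that cycle in one of the two directions. A contractible cycle adds $\pm4$ to the net number of left turns, and a non-contractible one adds $\pm2$. The triples cancel, since $n+2\cos4\vartheta=0$ and $\tilde n+2\cos2\vartheta=0$.

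Sum over $v$. A path that reaches the top has zero net turning and leaves no room for non-contractible loops. Hence $Z'/L$ is at most the sum of the absolute weights of the remaining boundary terms. In these terms the path is empty or returns to the bottom.

Fix such a path. We claim that the sum over loops lies between $0$ and the same sum with $\tilde n$ replaced by $n-1$. To see this, colour the loops, giving a non-contractible loop the weight $-1$ if red and $\tilde n+1\in[0,n-1]$ if blue. Given the blue loops, the normalised red sum is the correlation between the red spins at the two ends of the cylinder. This is an FK connection probability. It is non-negative and at most the probability that no red loop is non-contractible, which proves the claim.

So $Z'\le C_LZ\sup E[(1-1/n)^N]$. Here $N$ is the number of non-contractible loops, and the supremum is over boundary conditions with zero or two legs at the bottom. By Theorem 5.1, each block of height $L$ contains a plus cycle and a minus cycle around the cylinder with conditional probability at least $c$. Hence $Z'\le C_LZe^{-cM/L}$. ∎

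### 5.3 A criterion for macroscopic loops

**Lemma 5.3.** *There is $\epsilon_0>0$ with the following property. Let $1\le n\le1+\epsilon_0$ and $\frac12\le x\le1/\sqrt n$. If, for some $L\ge1/\epsilon_0$, we have $\gamma(r)\le\epsilon_0$ for all $r\in[L,L/\epsilon_0]$, then* (A2) *holds.*

*Proof.* Let $v(r)$ be the probability under $\mu^\tau_{\Lambda_{40r}}$ that $\xi$ connects $\Lambda_r$ to $\Lambda_{10r}^c$, maximised over $\tau$.

**Step 1: counting loops.** Suppose that $\gamma(r)\le c_0/2$ or $v(r)\le c_0/2$. Then the restriction of $\mu^+_{\Lambda_{40r}}$ to $\Lambda_r$ is within $c_0/2$ of its flip. In the second case, this is seen by flipping the red spins of the clusters that meet $\Lambda_r$. By Theorem 5.1(2),
$$\mu^-_{\Lambda_{40r}}(\mathrm{Circ}_{r/2})\ge c_0/2.\tag{5.1}$$
By the FKG inequality, $\Lambda_{200r}\setminus\Lambda_{100r}$ then contains a plus circuit with probability at least $c$, for any boundary conditions on this annulus.

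Reveal the minus clusters of the annulus that touch its inner boundary, in cyclic order. At each stage, the conditional probability of finding no further crossing cluster is at least $c/n^2$. Indeed, we may take minus spins outside the annulus, by monotonicity. Turning the revealed clusters to plus then only alters how the four arcs around the unexplored sector are connected.

So the number of strands crossing the annulus has bounded expectation. By covering, the expected number of loops of diameter larger than $500r$ that meet $\Lambda_R$ is at most $C(R/r)^2$, for $R\ge r$. The same bound holds for strands crossing an annulus of that width inside $\Lambda_R$. Both bounds hold for any boundary conditions outside $\Lambda_{R+200r}$.

**Step 2: induction on scales.** Suppose that $v(r)\le c_0/2$. By Step 1, a blue loop of diameter larger than $500r$ meets $\Lambda_{10^5r}$ with probability at most $C(n-1)$.

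If there is no such loop, a crossing at scale $10^4r$ contains two crossings at scale $r$ that are $10^4r$ apart and use only small blue loops. There are boundedly many possible positions for them. One of the two events is determined by spins, colours and FK variables far from the other. Therefore
$$v(10^4r)\le C\big(v(r)^2+n-1\big).$$
If $n-1$ is small and $v$ is small at one scale, then $v\le c_0/2$ along a geometric sequence of scales. By (5.1), this excludes (A1).

**Step 3: the first scale.** Let $r=10^3L$. At a cost $\gamma(20r)+C(n-1)$, we may assume plus boundary conditions on $\Lambda_{40r}$, and that no blue loop of diameter larger than $r/2$ meets $\Lambda_{11r}$.

Let $A_1=\Lambda_{2r}\setminus\Lambda_r$ and $A_2=\Lambda_{10r}\setminus\Lambda_{8r}$. Let $N_i$ be the number of clusters of $\xi$ that contain a crossing of $A_i$. Consecutive such clusters of opposite red spins are separated by a strand, so $EN_i\le C$ by Step 1.

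Let $S_i=\pm1$ if $N_i\ge1$ and all these clusters have red spin $\pm1$, and let $S_i=0$ otherwise. Given $\xi$, the expectation of $S_1S_2$ is non-negative. It is at least $2^{-N_1-N_2}$ if one cluster crosses both annuli.

On the other hand, in the absence of large blue loops, $S_1S_2$ may be computed from the spins and auxiliary variables in $\Lambda_{3r}$ and outside $\Lambda_{7r}$, respectively. The factor from $\Lambda_{3r}$ is odd under the spin flip. Hence $E[S_1S_2]\le C\gamma(3r)+C(n-1)$. For every $N$, we conclude that
$$v(r)\le C/N+C4^N\epsilon_0.$$
Take $N$ large and then $\epsilon_0$ small. ∎

### 5.4 Proofs of Theorems 1.1 and 1.2

*Proof of Theorem 1.1.* Apply Theorem 4.1 with $\epsilon\le\epsilon_0$ small compared to the constants of Lemma 5.2. We may take $\delta\le\epsilon_0$ small. By Lemma 5.2(1), (A1) holds on $\mathcal U^-$. By Lemma 5.3, (A2) holds on $\mathcal U^+$. In particular, the two sets are disjoint.

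For $n=1$, (I3) shows that the hypothesis of Lemma 5.3 holds with $\epsilon_0/2$ in the bound on $\gamma$, at a single $L$, for all $x\in[x_*+\delta,1]$. This is a statement about finitely many finite volumes. So there is $n_0\in(1,1+\delta]$ such that (A2) holds for $n\le n_0$ and $x_*+\delta\le x\le1/\sqrt n$. Decrease $n_0$ so that $x_c(n_0)<x_*+\delta$. For $x\le x_*-\delta$ and $n\ge1$, the model has exponential decay by [GM2].

Fix $n\in[1,n_0]$. The point $(n,x_c(n))$ is not in $\mathcal U^-$, by Theorem 5.1(4). It is not in $\mathcal U^+$, by Lemma 5.2(2). By Theorem 4.1(3), it is the only such point for this $n$.

Each of the intervals $[x_*-\delta,x_c(n))$ and $(x_c(n),x_*+\delta]$ is thus covered by two disjoint open sets, and so lies in one of them. The behaviour at $x_*-\delta$ and at $x_*+\delta$ shows that the first lies in $\mathcal U^-$ and the second in $\mathcal U^+$. ∎

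*Proof of Theorem 1.2.* By the above and Theorem 4.1(3), the point $(n,x_c(n))$ is $k$-regular for every $k$. By Proposition 3.5(a), given the outside of $\Lambda_{r_{k+1}}$, four strands cross $\Lambda_{r_{k+1}}\setminus\Lambda_{2r_k}$ with probability at most $CK^{-12/5}\le K^{-11/5}$. Multiply these bounds over the scales between $r$ and $R$. ∎
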